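\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
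\numberwithin{equation}{section}

\title[Shimura curves in characteristic $p$]{The gonality of Shimura curves over totally real fields in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Shimura curve of genus $g$ and arbitrary congruence level over an arbitrary totally real field $F$. We prove that the geometric gonality of $X$ modulo $\fp$ is greater than $(g-1)/9$ for every odd unramified prime $\fp$ of $F$ dividing neither the level nor the discriminant of the quaternion algebra. At unramified primes of degree one, and over $\C$, it is greater than $(g-1)/8$. This is the bound that Selberg's eigenvalue conjecture predicts over $\C$. We also prove the bound it predicts for linear series of every dimension.

The proof is a version of Stepanov's method. The auxiliary function is built from Pad\'e approximants in the crystalline period coordinate, and we use the $p$-curvature to show that it is not zero.

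At the finitely many remaining primes of each field we obtain a polynomial bound. It follows that only finitely many Shimura curves over fields of bounded degree have bounded gonality modulo some good prime.
\end{abstract}

\maketitle

\section{Introduction}

All curves in this paper are smooth, projective and connected. For a curve $X$ over an algebraically closed field, the \emph{gonality} $\gon X$ is the smallest degree of a finite map $X\to\PP^1$.

Let $F$ be a totally real number field and let $B$ be a quaternion algebra over $F$ that is split at exactly one real place. Let $U$ be a compact open subgroup of the finite id\`eles of $B$. The elements of $B^\times\cap U$ of totally positive reduced norm map onto a Fuchsian group $\Gamma\subset\PSL_2(\R)$. The \emph{Shimura curve} $X_\Gamma$ is the quotient $\Gamma\backslash\mathbb H$, with the cusps added if $B=M_2(\Q)$. We measure its size by
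$$\chi(\Gamma)=\frac{\operatorname{area}(\Gamma\backslash\mathbb H)}{4\pi}\geq g(X_\Gamma)-1.$$
For $\Gamma\subset\PSL_2(\Z)$ we have $\chi(\Gamma)=[\PSL_2(\Z):\Gamma]/12$. We call a prime $\fp$ of $F$ \emph{good} if $B$ is split at $\fp$ and $U=\GL_2(\cO_\fp)\times U^\fp$. At a good prime $\fp$ above $p$, the curve $X_\Gamma$ has a smooth reduction $X_{\Gamma,\fp}$ over $\Fbar_p$.

Over $\C$, lower bounds for the gonality come from spectral theory. Zograf \cite{Zograf} and Abramovich \cite{Abramovich} used the inequality of Yang and Yau \cite{YangYau} to show that $\gon X_\Gamma\geq\frac12\lambda\,\chi(\Gamma)$, where $\lambda$ is the spectral gap of the Laplacian. By Kim and Sarnak \cite{KimSarnak} for $F=\Q$, and by Blomer and Brumley \cite{BlomerBrumley} in general, $\lambda\geq 975/4096$. Selberg's conjecture $\lambda\geq 1/4$ would give $\gon X_\Gamma\geq\chi(\Gamma)/8$. For recent applications of such bounds, see Derickx and Stoll \cite[Section 3]{DerickxStoll}.

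The gonality can drop under reduction, so these results give no information in characteristic $p$. Poonen \cite{Poonen} counted supersingular points, following Ogg \cite{Ogg}, to prove that the gonality of modular curves over $\Fbar_p$ tends to infinity when $p$ is fixed. He also raised the possibility of a linear bound. Derickx and Najman \cite{DN} found all hyperelliptic and trigonal reductions of the curves between $X_1(N)$ and $X_0(N)$. They conjectured that for each $d$ only finitely many modular curves have gonality $d$ at some prime of good reduction, and suggested a linear bound with a constant independent of $p$. Since the complex bound holds for all Shimura curves with a single constant, one is led to the following question.

\begin{question}\label{q1}
Is there a constant $c>0$, independent of $F$, $B$, $U$ and $\fp$, such that $\gon X_{\Gamma,\fp}\geq c\,\chi(\Gamma)$ for every good prime $\fp$?
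\end{question}

We show that the answer is yes at all odd unramified primes, whatever their residue degree.

\begin{theorem}\label{t1}
Let $X_\Gamma$ be a Shimura curve over a totally real field $F$, and let $\fp$ be a good prime that is unramified over the rational prime $p$.
\begin{itemize}
\item[a)] If $p$ is odd, then
$$\gon X_{\Gamma,\fp}>\frac{p^2-1}{8p^2}\,\chi(\Gamma)\geq\frac{\chi(\Gamma)}9.$$
\item[b)] If $\fp$ has residue degree one, then $\gon X_{\Gamma,\fp}>\chi(\Gamma)/8$. Here $p=2$ is allowed.
\end{itemize}
\end{theorem}

The modular curves considered in \cite{DN} are the case $B=M_2(\Q)$ of part b). The main difficulty is at primes of residue degree greater than one, which do not occur over $\Q$.

Our second result concerns linear series of any dimension. Over $\C$ it is the bound one would get from Selberg's conjecture and the inequality of Bourguignon, Li and Yau \cite{BLY}. The proof is unconditional.

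\begin{theorem}\label{t2}
Let $r\geq1$. Let $X$ be either the complex curve $X_\Gamma$, or its reduction at a good unramified prime of degree one above some $p>\max(d,(r+1)^2)$. If $X$ has a line bundle of degree $d$ with $r+1$ linearly independent sections, then
$$d>\frac{r}{4(r+1)}\,\chi(\Gamma).$$
In particular $\gon X_\Gamma>\chi(\Gamma)/8$ for every complex Shimura curve.
\end{theorem}

We do not answer Question \ref{q1} at primes ramified over $\Q$, or at primes of large residue degree above $2$. The following weaker statement includes these primes.

\begin{theorem}\label{t3}
There are positive constants $c(F)$, $c_1,c_2,\dots$ and $c$ such that the following hold for every Shimura curve $X_\Gamma$ over $F$ and every good prime $\fp$.
\begin{itemize}
\item[a)] $\gon X_{\Gamma,\fp}\geq c(F)\,\chi(\Gamma)$.
\item[b)] $\gon X_{\Gamma,\fp}\geq c_{[F:\Q]}\,\chi(\Gamma)^{1/3}$.
\item[c)] If $\fp$ is unramified over $\Q$, then $\gon X_{\Gamma,\fp}\geq c\,\chi(\Gamma)^{1/2}$.
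\end{itemize}
Consequently, for each $d$, only finitely many Shimura curves over all totally real fields have gonality at most $d$ at some good unramified prime. Over fields of bounded degree, only finitely many have gonality at most $d$ at some good prime.
\end{theorem}

The proof has two steps. Let $q$ be the norm of $\fp$ and let $u$ be a function on the reduced curve. There is a Frobenius endomorphism $\Phi$ of degree $q^2$ that fixes the $(q-1)\chi$ supersingular points. So $u\circ\Phi-u$ vanishes at these points, but this only gives $\deg u\gg\chi/q$. In Section \ref{sec:bounds} we expand $u$ in the period coordinate of the Dieudonn\'e crystal, take a Pad\'e approximant of degree about $q/4$, and evaluate it at the conjugate filtration. The result agrees with $u\circ\Phi$ to order about $q/2$ at every supersingular point. This recovers the missing factor $q$, provided that the two functions are not equal.

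In Section \ref{sec:nonvanishing} we find an approximant for which they are not equal. When $q=p$ this follows from the non-vanishing of the $p$-curvature. When $q>p$ the relevant connection has $p$-curvature zero and the Pad\'e table may be degenerate. We then bound the size and the position of its bad blocks by Frobenius descent.

The general scheme is that of Stepanov \cite{Stepanov} and Bombieri \cite{Bombieri}. Our auxiliary section is a Frobenius Wronskian in the style of St\"ohr and Voloch \cite{SV}, with coefficients in a symmetric power of the crystal. Differential equations have been used in Stepanov's method before, for instance by Heath-Brown \cite{HB}, and Lemma \ref{lem:normal} is modelled on Shidlovsky's lemma from transcendence theory. The use of the Picard--Fuchs equation to study the Hasse invariant goes back to Igusa \cite{Igusa}. The many rational supersingular points on Shimura curves were exploited by Ihara \cite{Ihara}.

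\section{Background and notation}\label{sec:background}

Throughout, $\fp$ is a good prime of norm $q=p^f$. We put $k=\Fbar_p$ and $Q=q/p$. For a vector bundle $\mathcal E$ in characteristic $p$, we write $\mathcal E^{(p^i)}$ for its pullback under the $i$-th power of the absolute Frobenius.

\subsection{Reduction of Shimura curves}

The following facts are due to Deligne and Rapoport \cite{DR} for $B=M_2(\Q)$ and to Carayol \cite[Sections 6 and 9--11]{Carayol} for $F\neq\Q$. For division algebras over $\Q$, see \cite{Buzzard}.

\begin{proposition}\label{prop:model}
Suppose that $U^\fp$ is sufficiently small. Then $X_\Gamma$ has a smooth projective model over the ring of integers of $F_\fp^{\rm nr}$, functorial in $U^\fp$. Let $X$ be its special fibre, let $C\subset X$ be the set of cusps, and put $\chi=\chi(\Gamma)=\frac12\deg\Omega_X(C)$.
\begin{itemize}
\item[a)] There is a one-dimensional $\fp$-divisible $\cO_\fp$-module $\mathbf E$ of $\cO_\fp$-height $2$ on $X\setminus C$. At each point it is the universal deformation in characteristic $p$ of its fibre.
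\item[b)] The set $S$ of \emph{supersingular} points, at which $\mathbf E$ is connected, has $(q-1)\chi$ elements.
\item[c)] There is a purely inseparable $k$-morphism $\Phi:X\to X$ of degree $q^2$ that fixes every point of $S$.
\end{itemize}
\end{proposition}

The map $\Phi$ is the $q^2$-power Frobenius composed with the central Hecke operator at $\fp$ or its inverse. The count in b) is the genus formula for the covering of level $\Gamma_0(\fp)$. This covering has degree $q+1$, and its special fibre consists of two copies of $X$ crossing transversally along $S$.

For arbitrary $U$, choose a sufficiently small normal open subgroup $U'\subset U$, still maximal at $\fp$, such that $X_{\Gamma'}$ has genus at least $2$. The quotient of the model of $X_{\Gamma'}$ by $\Gamma/\Gamma'$ is a smooth model of $X_\Gamma$ \cite[Notes on Chapters 8 and 10]{KM}. Its special fibre is $X_{\Gamma,\fp}$. The map
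\begin{equation}\label{eq:cover}
X_{\Gamma',\fp}\longrightarrow X_{\Gamma,\fp}
\end{equation}
has degree $[\Gamma:\Gamma']=\chi(\Gamma')/\chi(\Gamma)$. It is separable, because $\Gamma/\Gamma'$ acts faithfully on $X_{\Gamma',\fp}$ by \cite[Theorem 1.11]{DM}.

\subsection{The Dieudonn\'e crystal}

Until the end of Section \ref{sec:nonvanishing}, $X$ is as in Proposition \ref{prop:model} and $\fp$ is unramified over $p$.

\begin{proposition}\label{prop:crystal}
There is a vector bundle $\cG$ of rank $2$ and degree $0$ on $X$, with a connection $\nabla$ having logarithmic poles along $C$, such that the following hold for $\cH=\cG^{(Q)}$.
\begin{itemize}
\item[a)] There is a line subbundle $\omega\subset\cH$ of degree $\chi$ for which the pulled back connection induces an isomorphism $\omega\to(\cH/\omega)\otimes\Omega_X(C)$.
\item[b)] There is a horizontal line subbundle $\cN_0\subset\cG$ such that $\cN=\cN_0^{(Q)}$ has degree $-q\chi$, and $\cN_x=\omega_x$ exactly when $x\in S$.
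\item[c)] The $p$-curvature of $(\cG,\nabla)$ is nilpotent and non-zero.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $C$ is empty. Let $\DD$ be the contravariant Dieudonn\'e crystal of $\mathbf E$ evaluated on $X$ \cite{BBM}. It is a bundle of rank $2f$ with a connection, a Hodge line subbundle $\omega$, and a horizontal map $\mathsf F:\DD^{(p)}\to\DD$. The kernel of $\mathsf F$ is $\omega^{(p)}$, and the Verschiebung identifies its cokernel with $\omega^{(p)}$.

The action of $\cO_\fp/p=\F_q$ gives a horizontal decomposition $\DD=\bigoplus_{i\in\Z/f\Z}\DD_i$ into bundles of rank $2$. We number them so that $\omega\subset\DD_0$ and $\mathsf F(\DD_i^{(p)})\subset\DD_{i+1}$. For $i\neq0$ the map $\DD_i^{(p)}\to\DD_{i+1}$ is an isomorphism. So for $\cG=\DD_1$ we get a horizontal isomorphism $\cH=\cG^{(Q)}\cong\DD_0$ and a horizontal exact sequence
\begin{equation}\label{eq:conj}
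0\to(\cH/\omega)^{(p)}\to\cG\to\omega^{(p)}\to0.
\end{equation}
Hence $\deg\cH=q\deg\cH$, and both $\cH$ and $\cG$ have degree $0$.

By Grothendieck--Messing theory \cite{Messing}, first order deformations of $\mathbf E_x$ correspond to first order deformations of the line $\omega_x\subset\cH_x$. Proposition \ref{prop:model} a) therefore gives the isomorphism in a), and this isomorphism gives $\deg\omega=\chi$.

Let $\cN_0$ be the subbundle in \eqref{eq:conj}. Then $\deg\cN=-q\chi$. The semilinear map $\mathsf F^f$ on $\cH_x$ has kernel $\omega_x$ and image $\cN_x$, and it is nilpotent exactly when $\mathbf E_x$ is connected. This proves b).

The outer terms of \eqref{eq:conj} have $p$-curvature zero, so the $p$-curvature of $\cG$ is nilpotent. Its non-vanishing is an instance of Katz's formula \cite{Katz72}, which we check directly. Evaluate the crystal on a lift $W(k)[[t]]$ of a completed local ring, with Frobenius lift $t\mapsto t^p$. Writing $\nabla_t=\nabla(d/dt)$, we have $\nabla_t\mathsf F=pt^{p-1}\mathsf F\nabla_t$. Let $e,e'$ be a basis of the summand with index $0$, where $e$ lifts a generator of $\omega$. By a) we have $\nabla_te=\alpha e+\kappa e'$ with $\kappa$ a unit. Write $\mathsf Fe=pb$ and $\mathsf Fe'=c$. Modulo $p$ we have
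$$c\neq0,\qquad\nabla_tc=0,\qquad\nabla_tb=t^{p-1}\kappa^pc.$$
Hence $\nabla_t^pb=-\kappa^pc\neq0$.

If $C$ is not empty, then $F=\Q$ and $Q=1$. The argument above applies on $X\setminus C$, where $\cH=\cG$ is the de Rham cohomology of the universal elliptic curve. We extend it by the logarithmic de Rham cohomology, which has degree $0$ and satisfies a) \cite[Appendix 1]{Katz73}. The map $\omega\to\cH/\cN\cong\omega^p$ is the Hasse invariant, which is a unit at the cusps. So b) also holds on all of $X$.
\end{proof}

\subsection{Taylor expansions}

Let $K=k(X)$, let $t\in K$ be a separating element, and let $z$ be an indeterminate. The Hasse derivatives define a ring homomorphism
$$T:K\to K[z]/(z^q),\qquad Tu=\sum_{i<q}(D^{(i)}u)\,z^i,\qquad Tt=t+z.$$
For $g\in\cG_K$ write $g^{(Q)}\in\cH_K$ for its pullback, so that $(ug)^{(Q)}=u^Qg^{(Q)}$. We define $T=\sum_{i<q}D^{(i)}z^i$ on $\cH_K$ by
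\begin{equation}\label{eq:T}
T\bigl(u\,g^{(Q)}\bigr)=Tu\cdot\sum_{a<p}\frac{(\nabla_t^ag)^{(Q)}}{a!}\,z^{aQ}\ \in\ \cH_K[z]/(z^q).
\end{equation}
This is well defined by the Leibniz rule. The operator $D^{(1)}$ is the pulled back connection. The same formula defines $T$ on $\Sym^m\cH_K^\vee$, the space of binary forms of degree $m$ on $\cH_K$. We will use the following properties.

\begin{itemize}
\item[(T1)] We have $T(A(h))=(TA)(Th)$ for a form $A$ and $h\in\cH_K$. If $0\ne c\in\cN_K$, then $Tc$ is a unit multiple of $c$.
\item[(T2)] Write $T_z$ to indicate the variable. Then $T_wT_z\equiv T_{z+w}$ modulo $(z,w)^q$.
\item[(T3)] Let $I$ be the kernel of $K\otimes_kK\to K$, and identify $K[z]/(z^q)$ with $(K\otimes_kK)/I^q$ by $z=1\otimes t-t\otimes1$. Then $T$ does not depend on $t$.
\item[(T4)] Let $t$ be a local parameter at $x$. If $x\notin C$, then $D^{(i)}$ preserves regularity at $x$. If $x\in C$, then $t^iD^{(i)}$ does.
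\end{itemize}

Property (T1) follows from the Leibniz rule and the horizontality of $\cN_0$. For (T2), note that $(z+w)^Q=z^Q+w^Q$ and that $z^{aQ}w^{bQ}\in(z,w)^q$ when $a+b\geq p$. Property (T3) holds because \eqref{eq:T} is the Frobenius pullback of the Taylor expansion of $\nabla$ modulo $I^p$, which is intrinsic \cite[Section 4]{BO}. For (T4) at a cusp, use $q=p$ and $t^i\nabla_t^i=\prod_{j<i}(t\nabla_t-j)$.

We write $\Psi=\nabla_t^p$ for the $p$-curvature. It is $K$-linear and acts as a derivation on $\Sym\cG_K^\vee$. Being nilpotent, it kills the horizontal line $\cN_0$. So by Proposition \ref{prop:crystal} c) there is a basis $\mathsf x,\mathsf y$ of $\cG_K^\vee$, with $\mathsf y$ vanishing on $\cN_0$, such that
\begin{equation}\label{eq:psi}
\Psi=\mathsf y\,\frac{\partial}{\partial\mathsf x}.
\end{equation}

\section{Bounds from Pad\'e approximants}\label{sec:bounds}

Let $L$ be a line bundle of degree $d$ on $X$ with linearly independent sections $s_0,\dots,s_r$, where $r\geq1$. Choose non-zero rational sections $e$ of $\omega$, $c$ of $\cN$ and $\sigma$ of $L$, and put $u_i=s_i/\sigma\in K$. For $m\geq0$ let
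$$\cV=(\Sym^m\cH^\vee)^{\oplus(r+1)},\qquad N=\operatorname{rank}\cV=(r+1)(m+1).$$
This bundle has degree $0$. The operators $D^{(i)}$ act on $\cV_K$ componentwise.

\begin{definition}
An \emph{approximant of degree $m$} is a vector $v=(A_0,\dots,A_r)\in\cV_K$. We put
$$E(v)=\sum_iA_i(Te)\,Tu_i\in K[z]/(z^q),\qquad \Theta(v)=\sum_iA_i(c)\,\Phi^*u_i\in K.$$
The \emph{order} of $v$ is the largest $n\leq q$ such that $z^n$ divides $E(v)$.
\end{definition}

Both $E$ and $\Theta$ are $K$-linear in $v$. The order of $v$ and the vanishing of $\Theta(v)$ do not depend on the choices of $t$, $e$, $c$ and $\sigma$.

\begin{proposition}\label{prop:bound}
Suppose that $N-1\leq q$ and that the approximants of degree $m$ and order at least $N-1$ form a line $Kv$. Let $n$ be the order of $v$. If $\Theta(v)\neq0$, then
\begin{equation}\label{eq:main}
(q^2+N-1)\,d\ \geq\ \bigl(n(q-1)-mq-(N-1)(N-2-m)\bigr)\,\chi.
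\end{equation}
\end{proposition}

\begin{proof}
Write $E=\sum_jE_jz^j$ with $E_j\in\cV_K^\vee$. By assumption $E_0,\dots,E_{N-2}$ are linearly independent with common kernel $Kv$. Hence
$$W_0=E_0\wedge\dots\wedge E_{N-2}\in\textstyle\bigwedge^{N-1}\cV_K^\vee=\cV_K\otimes\det\cV_K^\vee$$
is a non-zero multiple of $v$.

Replacing $e$ by $\alpha e$ and $\sigma$ by $\beta\sigma$ multiplies $E$ by $T(\alpha^m\beta^{-1})$. By (T3), replacing $t$ by $t'$ replaces $z$ by $z'=(dt'/dt)z+\cdots$. Each of these changes acts on the $E_j$ by a triangular matrix. It follows that
$$W=W_0\otimes(e^{-m}\sigma)^{N-1}\otimes(dt)^{\binom{N-1}2}$$
is independent of all choices. Choosing local generators and a local parameter at a given point, we see from (T4) that $W$ is a global section of $\cV\otimes\cM$, where
$$\cM=\det\cV^\vee\otimes(\omega^{-m}\otimes L)^{N-1}\otimes\Omega_X(C)^{\binom{N-1}2}.$$

Restricting forms to $\cN$ and pairing with the sections $\Phi^*s_i$ defines a morphism $\cV\to\cN^{-m}\otimes\Phi^*L$, which is $\Theta$ at the generic point. So $\Theta(W)$ is a non-zero global section of $\cM\otimes\cN^{-m}\otimes\Phi^*L$. This line bundle has degree
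\begin{equation}\label{eq:degree}
(N-1)\bigl(d+(N-2-m)\chi\bigr)+mq\chi+q^2d.
\end{equation}

We claim that $\Theta(W)$ vanishes to order at least $n$ at each $x\in S$. Let $t$ be a local parameter at $x$ and let $e,c,\sigma$ be local generators. Since $\omega_x=\cN_x$, we may assume that $e=c+th$ with $h$ regular at $x$. After trivializing $\cM$, we can regard $W=(A_0,\dots,A_r)$ as an approximant of order $n$ that is regular at $x$.

Now apply the ring homomorphism
$$\cO_{X,x}[z]/(z^q)\to\cO_{X,x}/(t^q),\qquad z\mapsto-t.$$
It kills $Tt=t+z$. Hence it sends $Tu_i$ to the constant $u_i(x)$. By (T1) it sends $Te=Tc+(t+z)Th$ to $\gamma c$ for a unit $\gamma$. As $z^n$ divides $E(W)$, we obtain
$$\gamma^m\sum_iA_i(c)\,u_i(x)\equiv0\pmod{t^n}.$$
The map $\Phi$ fixes $x$ and is purely inseparable of degree $q^2$, so $\Phi^*u_i\equiv u_i(x)$ modulo $t^{q^2}$. This proves the claim.

Thus \eqref{eq:degree} is at least $n\cdot\#S=n(q-1)\chi$, which is \eqref{eq:main}.
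\end{proof}

To verify the hypotheses of Proposition \ref{prop:bound}, we will differentiate approximants.

\begin{lemma}\label{lem:derivative}
Let $v$ be an approximant of order $n$, and let $i\leq n$ with $i<q$.
\begin{itemize}
\item[a)] The order of $D^{(i)}v$ is at least $n-i$. If $n<q$, it equals $n-i$ exactly when $p\nmid\binom ni$.
\item[b)] If $\Theta(v)=0$, then $\Theta(D^{(i)}v)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply $T_w$ to the coefficients of $E(v)$. By (T1) and (T2),
$$\sum_{j\geq n}T_w(E_j(v))\,z^j\equiv\sum_iw^i\,E(D^{(i)}v)(z+w)\pmod{(z,w)^q}.$$
Substitute $z-w$ for $z$. We find that $\sum_iw^iE(D^{(i)}v)(z)$ has no terms of total degree less than $n$. If $n<q$, its part of degree $n$ is $E_n(v)(z-w)^n$. This proves a).

Each $\Phi^*u_j$ is a $q^2$-th power, so it is fixed by $T$. By (T1), $T(\Theta(v))$ is therefore a unit multiple of $\sum_i\Theta(D^{(i)}v)z^i$. This proves b).
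\end{proof}

\section{Non-vanishing of the auxiliary section}\label{sec:nonvanishing}

\subsection{Primes of degree one}

In this subsection $q=p$, so $\cH=\cG$ and $D^{(1)}=\nabla_t$. We assume that the Wronskian of $u_0,\dots,u_r$ is not zero.

\begin{lemma}\label{lem:normal}
If $N\leq p$, then the approximants of degree $m$ and order at least $N-1$ form a line $Kv$, and $\Theta(v)\neq0$.
\end{lemma}

\begin{proof}
Let $V_n\subset\cV_K$ be the subspace of approximants of order at least $n$. We first show that $V_1$ contains no non-zero subspace $V$ stable under $\nabla_t$.

Such a $V$ would be stable under the nilpotent operator $\Psi$. So $V\cap\ker\Psi$ would be non-zero and stable under $\nabla_t$. Since $m<p$, equation \eqref{eq:psi} gives $\ker\Psi=K^{r+1}\mathsf y^m$. The line $K\mathsf y$ is horizontal, so $V\cap\ker\Psi=V'\mathsf y^m$ for a subspace $V'\subset K^{r+1}$ stable under $d/dt$. We have $\mathsf y(e)\neq0$, so every $(a_i)\in V'$ satisfies $\sum_ia_iu_i=0$. Differentiating repeatedly gives $\sum_ia_i\,d^ju_i/dt^j=0$ for all $j$. As the Wronskian is not zero, $V'=0$, a contradiction.

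By Lemma \ref{lem:derivative} we have $\nabla_tV_{n+1}\subset V_n$. So for $1\leq n<p$, the equality $V_n=V_{n+1}$ forces $V_n=0$. Also $V_0\neq V_1$, and each $V_{n+1}$ has codimension at most one in $V_n$. Hence $\dim V_n=N-n$ for $0\leq n\leq N$.

Thus $V_{N-1}=Kv$, where $v$ has order exactly $N-1<p$. By Lemma \ref{lem:derivative} a), the vectors $D^{(i)}v$ with $0\leq i<N$ have the distinct orders $N-1-i$. So they form a basis of $\cV_K$. If $\Theta(v)$ were zero, Lemma \ref{lem:derivative} b) would show that $\Theta$ vanishes on all of $\cV_K$, which is false.
\end{proof}

\begin{proposition}\label{prop:degone}
Suppose that $q=p$ and that the Wronskian of $u_0,\dots,u_r$ is not zero. If $r=1$ or $p\geq(r+1)^2$, then $d>\frac{r}{4(r+1)}\chi$.
\end{proposition}

\begin{proof}
Let $N\leq p$ be a positive multiple of $r+1$. By Lemma \ref{lem:normal} we may apply \eqref{eq:main} with $n=N-1$. This gives
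\begin{equation}\label{eq:degone}
(p^2+N-1)\,d\geq(N-1-m)(p+1-N)\,\chi=\frac r{r+1}\,N(p+1-N)\,\chi.
\end{equation}
If $p\geq(r+1)^2$, choose $N$ with $|N-(p+1)/2|\leq(r+1)/2$. Then $0<N\leq p$, and
$$4N(p+1-N)\geq(p+1)^2-(r+1)^2>p^2+N-1,$$
which gives the result. If $r=1$ and $p\in\{2,3\}$, then \eqref{eq:degone} with $N=2$ gives $d\geq\chi/5$.
\end{proof}

\subsection{Primes of higher degree}

In this subsection $f\geq2$ and $r=1$. We assume that the function $u=u_1/u_0$ satisfies $du\neq0$.

For approximants $v=(A_0,A_1)$ and $v'=(A_0',A_1')$, of degrees $m$ and $m'$, put $[v,v']=A_0A_1'-A_1A_0'$. This is a form of degree $m+m'$. We call $v$ \emph{reduced} if $A_0$ and $A_1$ are coprime. Suppose that $v$ is reduced and $[v,v']=0$. Then $v'\in Kv$ as soon as $v'$ is reduced or $m'=m$.

By Proposition \ref{prop:crystal} a), the vectors $e$ and $D^{(1)}e$ are linearly independent. Hence for a form $G$ and $b\leq q$,
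\begin{equation}\label{eq:mult}
z^b\mid G(Te)\iff G\text{ has a zero of multiplicity at least $b$ at the line }\omega_K.
\end{equation}

\begin{lemma}\label{lem:det}
Let $v,v'$ be approximants of degrees $m,m'$ and orders $n,n'$. Then $[v,v']=0$ in each of the following cases:
\begin{itemize}
\item[a)] $\min(n,n')>m+m'$;
\item[b)] $\min(n,n')\geq m+m'$ and $\Theta(v)=\Theta(v')=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $[v,v'](Te)\,Tu_0=E(v)A_1'(Te)-E(v')A_1(Te)$. By \eqref{eq:mult}, the form $[v,v']$ vanishes at $\omega_K$ with multiplicity at least $\min(n,n')$. In case b) it also vanishes at the line $\cN_K$, which is different from $\omega_K$. In both cases it has more zeros than its degree.
\end{proof}

\begin{definition}
Let $j$ be an integer with $1\leq j\leq(q+1)/2$. A \emph{$j$-th convergent} is a reduced approximant of degree $m\leq j-1$ and order $n\geq m+j$.
\end{definition}

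A $j$-th convergent exists. Indeed, by counting dimensions there is a non-zero approximant of degree $j-1$ and order at least $2j-1$. Divide it by the greatest common divisor of its components, say of degree $j-1-m$. By \eqref{eq:mult}, the quotient has order at least $m+j$. By Lemma \ref{lem:det} a), the $j$-th convergent is unique up to a scalar. We denote it by $v_j$, and we call $j$ \emph{bad} if $\Theta(v_j)=0$.

\begin{lemma}\label{lem:good}
If $j$ is not bad, then $(q^2+q)\,d\geq j(q+1-2j)\,\chi$.
\end{lemma}

\begin{proof}
Let $m$ be the degree of $v_j$. By Lemma \ref{lem:det} a), the approximants of degree $m$ and order at least $2m+1$ form the line $Kv_j$. Proposition \ref{prop:bound}, with $N=2m+2$ and $n\geq m+j$, gives
$$(q^2+2m+1)\,d\geq\bigl(j(q-1)-2m(m+1)\bigr)\chi.$$
Now use $m\leq j-1$ and $2m+1\leq q$.
\end{proof}

So we need an index near $(q+1)/4$ that is not bad. The next lemma restricts the size and the position of a block of bad indices.

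\begin{lemma}\label{lem:block}
Let $j$ be bad, and let $v=v_j$ have degree $m$ and order $n$. Let $P$ be the least power of $p$ with $P>n-2m$. Then $P\leq Q$ and $P$ divides $n$.
\end{lemma}

\begin{proof}
Let $i\leq\min(n-2m,Q)$. By Lemma \ref{lem:derivative}, the approximant $D^{(i)}v$ has order at least $2m$ and is killed by $\Theta$. Lemma \ref{lem:det} b) then gives
\begin{equation}\label{eq:stable}
D^{(i)}v\in Kv\qquad\text{for }i\leq\min(n-2m,Q).
\end{equation}

Suppose that $n-2m\geq Q$. Write $v$ in the basis of monomials in $\mathsf x^{(Q)}$ and $\mathsf y^{(Q)}$, and scale it so that one coordinate is $1$. For $0<i<Q$ the operator $D^{(i)}$ acts coordinatewise, so \eqref{eq:stable} gives $D^{(i)}v=0$. Hence the coordinates of $v$ are $Q$-th powers. That is, $v=\tilde v^{(Q)}$ for some $\tilde v\in(\Sym^m\cG_K^\vee)^2$.

By \eqref{eq:T} we have $D^{(Q)}v=(\nabla_t\tilde v)^{(Q)}$. So \eqref{eq:stable} shows that the line $K\tilde v$ is stable under $\nabla_t$. It is then killed by the nilpotent operator $\Psi$. By \eqref{eq:psi}, both components of $v$ have derivative zero with respect to $\mathsf x^{(Q)}$. Therefore the rational function $A_0/A_1$ on the projective line over $K$ has differential zero.

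We have $A_0(e)+uA_1(e)=0$ and $v$ is reduced, so $A_1(e)\neq0$. Since $n\geq Q\geq2$,
$$Tu\equiv-(A_0/A_1)(Te)\pmod{z^2}.$$
The right side has no linear term in $z$. This contradicts $du\neq0$. Hence $n-2m<Q$, which means that $P\leq Q$.

If $n=q$, then clearly $P\mid n$. Otherwise let $p^a<P$. By \eqref{eq:stable}, the order of $D^{(p^a)}v$ is at least $n$. So Lemma \ref{lem:derivative} a) gives $p\mid\binom n{p^a}$. By Lucas' theorem, the coefficient of $p^a$ in the base $p$ expansion of $n$ is zero. This holds for all $p^a<P$, so $P\mid n$.
\end{proof}

\begin{proposition}\label{prop:higher}
Suppose that $p$ is odd, $f\geq2$, $r=1$ and $du\neq0$. Then $d>\frac{p^2-1}{8p^2}\chi$.
\end{proposition}

\begin{proof}
Put $\theta=(q+1)/4$. We claim that there is an integer $j$ that is not bad and satisfies
\begin{equation}\label{eq:near}
|j-\theta|\leq(Q+1)/4.
\end{equation}
Every integer satisfying \eqref{eq:near} lies between $1$ and $(q+1)/2$.

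Let $j_0$ be an integer nearest to $\theta$. If $j_0$ is not bad, we take $j=j_0$. Otherwise let $v=v_{j_0}$, let $m,n,P$ be as in Lemma \ref{lem:block}, and put
$$j_-=m,\qquad j_+=n-m+1.$$
By definition, $v$ is a $j$-th convergent exactly for the indices $j$ with $j_-<j<j_+$. In particular $j_-<\theta<j_+$.

The interval $[j_-,j_+]$ has length $n-2m+1\leq P$. Since $p$ is odd and $P\mid n$, the integer $2n-q$ is an odd multiple of $P$. So the distance from $\theta$ to the midpoint of the interval is
$$\Bigl|\frac{n+1}2-\theta\Bigr|=\frac{|2n-q+1|}4\geq\frac{P-1}4.$$
The endpoint $j$ nearest to $\theta$ therefore satisfies $|j-\theta|\leq P/2-(P-1)/4=(P+1)/4$. As $P\leq Q$, it satisfies \eqref{eq:near}.

This $j$ is not bad. Indeed, $v_j$ and $v$ are convergents for two consecutive indices, and they are not proportional. Convergents for consecutive indices always satisfy the inequality in Lemma \ref{lem:det} b). By that lemma, $\Theta$ cannot kill both of them. This proves the claim.

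For this $j$ we have
\begin{align*}
8j(q+1-2j)&=(q+1)^2-16(j-\theta)^2\\
&\geq q^2-Q^2+2(q-Q)>(1-p^{-2})(q^2+q).
\end{align*}
The result now follows from Lemma \ref{lem:good}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t1}]
Composing with \eqref{eq:cover} shows that
$$\frac{\gon X_{\Gamma,\fp}}{\chi(\Gamma)}\geq\frac{\gon X_{\Gamma',\fp}}{\chi(\Gamma')}.$$
So we may assume that $X=X_{\Gamma,\fp}$ is as in Proposition \ref{prop:model}. Let $u$ be a function of degree $\gon X$. It is not a $p$-th power, so $du\neq0$. Take $L=u^*\cO(1)$ with its two standard sections, whose Wronskian is then non-zero. If $f=1$, Proposition \ref{prop:degone} proves b), and hence a). If $f\geq2$, part a) is Proposition \ref{prop:higher}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Consider first a reduction $X_{\Gamma,\fp}$. Choose the $r+1$ sections to have distinct orders of vanishing at some point. These orders lie between $0$ and $d<p$. The leading coefficient of the Wronskian at that point is a non-zero multiple of their Vandermonde determinant, so the Wronskian is not zero. It stays non-zero after pullback along the separable map \eqref{eq:cover}. This pullback multiplies $d$ and $\chi(\Gamma)$ by the same factor. Now apply Proposition \ref{prop:degone}.

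For the complex curve, choose a prime $p>\max(d,(r+1)^2)$ that splits completely in $F$, and a good prime $\fp$ above it. Line bundles of degree $d$ with at least $r+1$ independent sections form a closed subscheme of the degree $d$ relative Picard scheme of the smooth model. That Picard scheme is proper. So if $X_\Gamma$ has such a bundle, then so does $X_{\Gamma,\fp}$, and the first case applies.
\end{proof}

\section{The remaining primes}

Our argument uses that $\fp$ is unramified in Proposition \ref{prop:crystal}. It uses that $p$ is odd in Proposition \ref{prop:higher}: for $p=2$, Lemma \ref{lem:block} allows a block with $n=q/2$ that contains almost all indices. At these primes we fall back on the following form of Ogg's counting argument.

\begin{lemma}\label{lem:ogg}
For every good prime $\fp$ of norm $q$ we have
$$\gon X_{\Gamma,\fp}\geq\frac{q-1}{q^2+1}\,\chi(\Gamma)\geq\frac{\chi(\Gamma)}{3q}.$$
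\end{lemma}

\begin{proof}
By \eqref{eq:cover} we may assume that $X$ is as in Proposition \ref{prop:model}. Let $u:X\to\PP^1$ have degree $d$. The maps $u$ and $u\circ\Phi$ have degrees $d$ and $q^2d$. So they are different, and they agree at no more than $(q^2+1)d$ points. They agree on $S$, which has $(q-1)\chi$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Only finitely many primes of $F$ are ramified or lie above $2$. So a) follows from Theorem \ref{t1} and Lemma \ref{lem:ogg}.

Let $n=[F:\Q]$ and let $d_F$ be the discriminant of $F$. By Shimizu's formula \cite{Shimizu}, the group of norm one units of a maximal order of $B$ has
$$\chi=\frac{2\,d_F^{3/2}\zeta_F(2)}{(4\pi^2)^n}\prod_{\mathfrak q}(N\mathfrak q-1),$$
where $\mathfrak q$ runs over the finite primes ramified in $B$. Modulo centres, this group has index at most $2^{n-1}$ in the group of units of totally positive norm. For a suitable maximal order, the latter group contains $\Gamma$. Hence
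\begin{equation}\label{eq:volume}
\chi(\Gamma)\geq d_F^{3/2}(8\pi^2)^{-n}.
\end{equation}
Odlyzko's bounds \cite{Odlyzko} give $d_F\gg50^n$ for totally real fields. As $50^{3/2}>32\pi^2$, we get $\chi(\Gamma)\gg4^n$ with an absolute constant.

If $\fp$ lies above $2$, then $q\leq2^n\ll\chi(\Gamma)^{1/2}$. If $\fp$ is ramified, then it divides the different, so \eqref{eq:volume} gives $q\leq d_F\leq\bigl((8\pi^2)^n\chi(\Gamma)\bigr)^{2/3}$. In these two cases we apply Lemma \ref{lem:ogg}, and in all other cases Theorem \ref{t1}. This proves b) and c).

The finiteness statements follow from Borel's theorem \cite{Borel} that there are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded covolume.
\end{proof}

\end{document}
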